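\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\numberwithin{equation}{section}

\begin{document}
\title[Symmetry in complex hyperbolic space]{On the theorems of Gidas--Ni--Nirenberg and Serrin in complex hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the symmetry theorems of Gidas--Ni--Nirenberg and of Serrin, for an arbitrary Lipschitz nonlinearity, in complex hyperbolic space. They hold for all bounded domains when the dimension exceeds an absolute constant, and in every dimension when the inradius is small. Moving planes, which do not exist in this space, are replaced by a monotonicity formula along the level sets of the solution.
\end{abstract}

\maketitle

\section{Introduction}
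Two basic theorems describe the positive solutions of
\begin{equation}\label{eq}
\Delta u+f(u)=0
\end{equation}
which vanish on the boundary of a bounded Euclidean domain. Serrin \cite{Se} showed that if $|\nabla u|$ is constant on the boundary, then the domain is a ball. Gidas, Ni and Nirenberg \cite{GNN} showed that if the domain is a ball, then $u$ is radial. Both proofs use moving planes, and they extend to real hyperbolic space and to the hemisphere \cite{Mo,KP,KP2}.

For $f\equiv1$, Weinberger \cite{We} gave a proof of Serrin's theorem based on a $P$-function and on the Poho\v zaev identity. Ciraolo and Vezzoni \cite{CV} carried it over to space forms, for one affine nonlinearity determined by the curvature. Later extensions, such as \cite{FR}, keep a special nonlinearity and need a conformal vector field.

The natural spaces to consider next are the other symmetric spaces of rank one, which are isotropic but have nonconstant curvature. There both methods break down: there are no reflections in hypersurfaces, every conformal field is Killing, and geodesic spheres are not umbilical. The closest results we know of are the following. Solutions of overdetermined problems near small balls are studied in \cite{DEP}. In complex hyperbolic space, a closed embedded hypersurface of constant mean curvature is a sphere if it is Hopf (Wang \cite{Wa}) or stable (Kalaj \cite{Ka}).

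In this paper we treat \eqref{eq} for general $f$, with no stability, convexity or topological assumption. Let $M=\mathbb{C}H^n$, $n\ge2$, be the complex hyperbolic space of holomorphic sectional curvature $-4$. Lemma \ref{lem_pos} below provides two absolute constants $n_0$ and $r_0>0$. We call a bounded open set $\Omega\subset M$ \emph{admissible} if
\[
n\ge n_0,\qquad\text{or}\qquad \sup_{x\in\Omega}d(x,\partial\Omega)<r_0 .
\]
The second alternative does not restrict the diameter, the volume or the boundary curvature. Our main results are the following, where $f$ is any locally Lipschitz function on $[0,\infty)$.

\begin{theorem}\label{thm_GNN}
Let $\Omega\subset M$ be an admissible geodesic ball, and let $u\in C^2(\Omega)\cap C(\overline\Omega)$ be a positive solution of \eqref{eq} with $u=0$ on $\partial\Omega$. Then $u$ depends only on the distance from the center.
\end{theorem}

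\begin{theorem}\label{thm_Serrin}
Let $\Omega\subset M$ be admissible and connected, and let $u\in C^2(\Omega)$ be a positive solution of \eqref{eq} such that
\[
u(x)\to0\quad\text{and}\quad|\nabla u(x)|\to c>0\qquad\text{as } d(x,\partial\Omega)\to0 .
\]
Then $\Omega$ is a geodesic ball and $u$ is radial.
\end{theorem}

\begin{theorem}\label{thm_entire}
Let $n\ge n_0$, and let $f$ be smooth on $(0,\infty)$ with $f(0)=0$. Let $u$ be a positive solution of \eqref{eq} on $M$ with $u=O(e^{-(n+51)d(\cdot,o)})$ for some $o\in M$. Then $u$ is radial about some point.
\end{theorem}

We take $n_0\ge51$. Since $e^{-2n\,d(\cdot,o)}$ is superharmonic, the decay assumption in Theorem \ref{thm_entire} then holds whenever $u\to0$ at infinity and $f\le0$ near $0$. The proof also shows that, for every $n\ge2$, a closed connected embedded hypersurface with constant mean curvature $H>2n\coth r_0$ is a geodesic sphere. Here $H$ is the sum of the principal curvatures.

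The proof goes as follows. On each set $\{u>\mu\}$ we solve a quasilinear Dirichlet problem. Its solution $\varphi$ attaches to each point an osculating geodesic ball. It also gives a divergence-free field $v$, which moves these balls away from a fixed point without changing their radii. We show that
\[
\Phi(\mu)=\int_{\{u=\mu\}}|\nabla u|^2\,v\cdot\nu
\]
is nondecreasing, and is constant only if the level sets are concentric spheres. The function $1-e^{2\varphi}(1-|\nabla\varphi|^2)$ plays the role of Weinberger's $P$-function. The main difficulty is that the curvature produces a term which is \emph{linear} in the deviation from symmetry. We remove it by an explicit divergence identity (Lemma \ref{lem_id}).

The Euclidean counterpart of $v$ is the position vector corrected by the gradient of the torsion function. This field was used by G\'omez-Serrano, Park, Shi and Yao \cite{GPSY} for vortex patches. The idea of deforming all superlevel sets while preserving their volume goes back to Brock's continuous Steiner symmetrization \cite{Br}.

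We do not settle the case of large inradius when $n<n_0$, and we have not computed $n_0$ and $r_0$. All our identities hold for every $n\geq 2$. The restriction comes only from the algebraic inequality in Lemma \ref{lem_pos}.

\medskip
We write $X\cdot Y$ for the metric, also on tensors, and $J$ for the complex structure. Complex numbers act on vectors through $J$, and $h(X,Y)=X\cdot Y+i\,X\cdot JY$ is the Hermitian product, complex linear in $X$. For a symmetric endomorphism $B$ we put $B'=-JBJ$. The normal $\nu$ always points outwards.

\section{Proof of the results}

\subsection*{The auxiliary problem}
The Hessian of the function $\varphi_y=\log\cosh d(\cdot,y)$ is $N(\nabla\varphi_y)$, where
\[
N(p)=I-p\otimes p+Jp\otimes Jp,\qquad\text{that is,}\qquad N(p)\eta=\eta-h(p,\eta)p .
\]
Given $p\in T_xM$ with $|p|<1$, there is exactly one $y=y(x,p)$ with $\nabla\varphi_y(x)=p$. Fix $o\in M$ and set
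\[
t=|p|^2,\qquad w=1-t,\qquad q=\nabla\varphi_o(x).
\]
In the ball model centered at $x$ the points $y$ and $o$ are $-p$ and $-q$. Hence
\begin{equation}\label{cos}
\cosh^2d(y,o)=\frac{|1-h(q,p)|^2}{w(1-|q|^2)} .
\end{equation}
We fix $k=100$ and define
\[
\hat q=\frac{q}{1-h(q,p)},\qquad \zeta=w\hat q-p,\qquad \varpi=\cosh^{k+1}d(y,o),\qquad z(x,p)=\varpi\zeta .
\]
For a function $\varphi$ with $|\nabla\varphi|<1$, all these quantities are evaluated at $p=\nabla\varphi$, and we put
\[
F=e^{2\varphi},\qquad B=N(p)-\nabla^2\varphi,\qquad v=F^{-n}z .
\]

\begin{lemma}\label{lem_z}
We have $|\zeta|^2-|h(\zeta,p)|^2\le w$. Moreover $T:=-\partial z/\partial p$ equals $\varpi(A+K)$, where
\[
A=I+\frac{p\otimes p+k\,\zeta\otimes\zeta}{w}+w\,J\hat q\otimes J\hat q,\qquad
K\eta=\frac{(p\cdot\eta)\zeta-(\zeta\cdot\eta)p}{w}.
\]
For $p=\nabla\varphi$ and $G=TB$ we have
\begin{equation}\label{Dz}
\nabla_\eta z=(z\cdot p)\eta+(z\cdot Jp)J\eta-(p\cdot\eta)z+(Jp\cdot\eta)Jz+G\eta .
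\end{equation}
In particular $\diver v=F^{-n}\tr G=\varpi F^{-n}A\cdot B$.
\end{lemma}

\begin{proof}
Since $h(\zeta,p)=w/(1-h(q,p))-1$, formula \eqref{cos} gives $|\zeta|^2-|h(\zeta,p)|^2=w\tanh^2d(y,o)$. When $p$ varies in the direction $\eta$,
\[
\delta\zeta=-\eta-2(p\cdot\eta)\hat q+w\,h(\hat q,\eta)\hat q,\qquad
\delta\log\cosh d(y,o)=-\frac{\zeta\cdot\eta}{w},
\]
and the formula for $T$ follows.

Suppose next that $\varphi=\varphi_y$. Then $\varpi$ is constant. From $\nabla p=N(p)$ and $\nabla q=N(q)$ we get
\[
\nabla_\eta w=-2w\,p\cdot\eta,\qquad
\nabla_\eta\hat q=\frac{\eta}{1-h(q,p)}+h(\eta,p)\hat q .
\]
Hence $\nabla_\eta z=h(z,p)\eta-h(p,\eta)z$, which is \eqref{Dz} with $G=0$. For general $\varphi$ we have $\nabla p=N(p)-B$, and the chain rule adds the term $TB\eta$. Taking the trace gives $\diver z=2n\,z\cdot p+\tr G$. Since $K$ is skew, the last claim follows.
\end{proof}

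\begin{lemma}\label{lem_ex}
Let $\Omega\subset M$ be a bounded open set of class $C^{2,\alpha}$. There is a unique $\varphi\in C^{2,\alpha}(\overline\Omega)$ with $|\nabla\varphi|<1$ on $\overline\Omega$ such that
\begin{equation}\label{aux}
\diver v=0\quad\text{in }\Omega,\qquad\varphi=0\quad\text{on }\partial\Omega .
\end{equation}
It is negative in $\Omega$, and $\nabla\varphi\ne0$ on $\partial\Omega$. If $\Omega\subset B(o,L)$, then $\beta=v\cdot\nu$ satisfies
\begin{equation}\label{beta}
\int_{\partial\Omega}\beta=0,\qquad\int_{\partial\Omega}|\beta|\le2e^{(k+1)L}|\partial\Omega| .
\end{equation}
If $\Omega_1\subset\Omega_2$, then $\beta_1\ge\beta_2$ on $\partial\Omega_1\cap\partial\Omega_2$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $n$, $o$ and $\Omega$. Write $A=\frac{k+1}{w}p\otimes p+A_0$, where
\[
A_0=I-k(p\otimes\hat q+\hat q\otimes p)+w(k\,\hat q\otimes\hat q+J\hat q\otimes J\hat q).
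\]
Both $A_0$ and $e=A\cdot N(p)=(k+1)t+A_0\cdot N(p)$ are smooth up to $|p|=1$, and $e>0$ for $|p|<1$. We apply the continuity method to
\begin{equation}\label{hom}
A\cdot\nabla^2\varphi=\tau e,\qquad\varphi|_{\partial\Omega}=0,\qquad0\le\tau\le1 .
\end{equation}
The coefficients do not depend on the value of $\varphi$. So the comparison principle holds, the linearized problem is invertible, and $\varphi\le0$. By \cite[Theorems 13.7 and 6.6]{GT}, it suffices to bound $w$ from below.

Let $B(x_0,\rho)$ be an exterior ball tangent to $\partial\Omega$. Put $r=d(\cdot,x_0)$ and $R=\max_{\overline\Omega}r$. Let $\underline\varphi$ be the function of $r$ which vanishes at $r=\rho$ and has derivative $-\tanh(\lambda(R+1-r))$. Its second derivative is $\lambda w$. Since $A\nabla r\cdot\nabla r\ge1/w$ and $\nabla^2r$ annihilates $\nabla r$, we have $A\cdot\nabla^2\underline\varphi\ge\lambda-C$. Hence $\underline\varphi\le\varphi\le0$ for large $\lambda$, which bounds $w$ from below on $\partial\Omega$.

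For the interior bound put $\ell=\log w$. Then $\nabla^2\varphi\,p=-\frac w2\nabla\ell$, and \eqref{hom} reads
\begin{equation}\label{hom2}
-\tfrac{k+1}{2}\,p\cdot\nabla\ell+A_0\cdot\nabla^2\varphi=\tau e .
\end{equation}
Let $\lambda\ge2$, and suppose that $\ell-\lambda\varphi$ has an interior minimum at which $w\lambda^2\le1$. At that point $\nabla\ell=\lambda p$, $A\cdot\nabla^2\ell\ge0$ and $|\nabla^2\varphi\,p|\le1$. Differentiate \eqref{hom2} along $p$, using
\[
\nabla_p\nabla^2\varphi=-\tfrac w2(\nabla^2\ell+\nabla\ell\otimes\nabla\ell)-(\nabla^2\varphi)^2+O(1).
\]
With $C$ independent of $\lambda$, we find
\[
\tfrac w2A\cdot\nabla^2\ell+A_0\cdot(\nabla^2\varphi)^2\le C(1+|\nabla^2\varphi|).
\]
Since $A_0\cdot(\nabla^2\varphi)^2\ge|\nabla^2\varphi|^2-C|\nabla^2\varphi|$, we get $|\nabla^2\varphi|\le C$. Then \eqref{hom2} gives $\lambda\le C$. So, for a fixed large $\lambda$, the minimum of $\ell-\lambda\varphi$ lies on $\partial\Omega$ or at a point where $w>\lambda^{-2}$. As $|\varphi|\le\operatorname{diam}\Omega$, the lower bound for $w$ follows.

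The strong maximum principle and Hopf's lemma give $\varphi<0$ in $\Omega$ and $\nabla\varphi\neq0$ on $\partial\Omega$. Since $A>0$, the function $\sigma\mapsto z(x,\sigma\nu)\cdot\nu$ is decreasing. Thus $\beta\le z(x,0)\cdot\nu\le e^{(k+1)L}$, and \eqref{beta} follows from the divergence theorem. The same monotonicity and the comparison principle give the last claim.
\end{proof}

By the implicit function theorem, $\varphi$ depends smoothly on a smooth family of domains. By the estimates and uniqueness, the solutions converge in $C^2$ when the domains converge in $C^2$ and stay bounded in $C^{2,\alpha}$.

\subsection*{A divergence identity}
From now on $\varphi$ solves \eqref{aux}, so that $\tr G=0$. Set
\[
s=\sqrt{1-Fw}>0 .
\]
If $\varphi=\varphi_y-\log\cosh R$, then $s$ is the constant $\tanh R$. In general
\begin{equation}\label{grads}
\nabla F=2Fp,\qquad\nabla w=-2wp+2Bp,\qquad\nabla s=-\frac Fs\,Bp .
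\end{equation}
The variation of $v$ under a variation $\psi$ of $\varphi$ is $-\Lambda\psi$, where
\[
\Lambda\psi=F^{-n}T\nabla\psi+2n\,\psi\,v .
\]
We introduce the vector fields
\begin{gather*}
Y_1=Bz-(\tr B)z,\qquad Y_2=B'z,\qquad Y_3=(z\cdot p)B'p,\\
Y_4=(BJp\cdot Jp)z-(BJp\cdot z)Jp,\qquad Y_5=(Bp\cdot Jp)Jz-(Bp\cdot Jz)Jp,
\end{gather*}
and the coefficients
\[
a_1=1-F,\qquad a_2=\frac{2\,(1-F^{n+1/2})}{2n+1},\qquad a_3=\frac{a_1-a_2}{2n-1}.
\]
Then
\[
V=a_1Y_4+a_2(Y_2-Y_3)+a_3(wY_1+2wY_2+Y_5)
\]
vanishes on $\partial\Omega$.

\begin{lemma}\label{lem_id}
We have
\begin{equation}\label{identity}
\diver\bigl(\Lambda s+s^{-1}F^{1-n}V\bigr)=s^{-1}F^{1-n}Q,
\end{equation}
where $Q$ is the following quadratic form in $B$:
\begin{align*}
Q={}&\tr(BG)-\frac F{s^2}\,Bp\cdot(Gp-V)\\
&-a_1(GJp\cdot BJp+3Bz\cdot B'p)+a_2Q_2+a_3Q_3,\\
Q_2={}&\tr(GB')-GB'p\cdot p+Bz\cdot B'p+(z\cdot p)\tr(BB'),\\
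Q_3={}&w\tr(BG)+2w\tr(GB')+Bp\cdot(2Y_1+5Y_2)\\
&+(Bp\cdot Jp)\tr(JG)+JBp\cdot GJp .
\end{align*}
\end{lemma}

\begin{proof}
Differentiate $B=N(p)-\nabla p$ and use the Ricci identity. The terms not containing $B$ depend only on $p$. They cancel, because $B\equiv0$ for $\varphi=\varphi_y$. What remains is
\begin{equation}\label{codazzi}
\begin{split}
(\nabla_\xi B)\eta-(\nabla_\eta B)\xi={}&(p\cdot\eta)B\xi-(p\cdot\xi)B\eta-(Jp\cdot\eta)JB\xi\\
&+(Jp\cdot\xi)JB\eta-(JB\xi\cdot\eta-JB\eta\cdot\xi)Jp .
\end{split}
\end{equation}
Contracting with the metric and with $J$ gives
\begin{equation}\label{divB}
\diver B-\nabla\tr B=-\diver B'=(\tr B)p+Bp+B'p .
\end{equation}
Five expressions linear in $B$ will occur:
\begin{gather*}
\ell_1=B'p\cdot z,\qquad\ell_2=Bp\cdot z,\qquad\ell_3=(z\cdot p)\,B'p\cdot p,\\
\ell_4=(z\cdot p)\tr B,\qquad\ell_5=(z\cdot Jp)\,Bp\cdot Jp .
\end{gather*}
The products $p\cdot Y_1,\dots,p\cdot Y_5$ are $\ell_2-\ell_4$, $\ell_1$, $\ell_3$, $\ell_3$, $-\ell_5$. We claim that
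\begin{align*}
\diver Y_1&=2\ell_1+(2-2n)\ell_4+\tr(BG),\\
\diver Y_2&=-2\ell_1+\tr(GB'),\\
\diver Y_3&=\ell_1-3\ell_3+w\ell_4+\ell_5+GB'p\cdot p-Bz\cdot B'p-(z\cdot p)\tr(BB'),\\
\diver Y_4&=2w\ell_1+w\ell_2+(2n-4)\ell_3-GJp\cdot BJp-3Bz\cdot B'p,\\
\diver Y_5&=-w\ell_2+(4-2n)\ell_5+(Bp\cdot Jp)\tr(JG)+JBp\cdot GJp+Bp\cdot Y_2 .
\end{align*}
The first two formulas follow directly from \eqref{Dz} and \eqref{divB}. The third follows from
\begin{align*}
\diver(B'p)&=w\tr B-2B'p\cdot p-\tr(BB'),\\
\nabla(z\cdot p)&=z-(z\cdot p)p-(z\cdot Jp)Jp+G^{\mathsf T}p-Bz .
\end{align*}
For the fourth we use $\diver Jp=0$, $\diver z=2n\,z\cdot p$, and
\begin{align*}
\bigl((\nabla_zB)Jp-(\nabla_{Jp}B)z\bigr)\cdot Jp&=-t\ell_1-2t\ell_2-\ell_3+\ell_5,\\
\nabla_zJp&=Jz-(z\cdot p)Jp-(z\cdot Jp)p-JBz,\\
\nabla_{Jp}Jp&=-(1+t)p+B'p,\\
\nabla_{Jp}z&=(z\cdot p)Jp-(z\cdot Jp)p+tJz+GJp .
\end{align*}
For the fifth, note that $FBp$ is a gradient by \eqref{grads}. Therefore
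\[
F^{-1}\diver(FY_5)=(Bp\cdot Jp)\diver Jz+Bp\cdot[Jz,Jp],
\]
where
\begin{align*}
\diver Jz&=-2n\,z\cdot Jp+\tr(JG),\\
[Jz,Jp]&=-wz+2(z\cdot Jp)Jp+B'z-JGJp .
\end{align*}
This proves the claim.

The divergence of the skew tensor $F^{1-n}p\wedge z$ is, up to sign,
\[
F^{1-n}(Y_1+Gp)+(2n-1)Fw\,v ,
\]
so this field is divergence free. Hence
\[
-\diver(F^{1-n}Gp)=F^{1-n}\bigl(2\ell_1+2n\ell_2+\tr(BG)\bigr).
\]
Since $\Lambda s=2ns\,v-s^{-1}F^{1-n}Gp$, we obtain
\begin{equation}\label{divLs}
\diver\Lambda s=s^{-1}F^{1-n}\Bigl(2\ell_1+\tr(BG)-\frac F{s^2}Bp\cdot Gp\Bigr).
\end{equation}

It remains to check that $V$ removes the term $2\ell_1$. Writing $\dot a=2F\,da/dF$, we have
\[
\dot a_1=2a_1-2,\qquad\dot a_2=(2n+1)a_2-2,\qquad\dot a_3=2a_3-a_2=(2n+1)a_3-a_1 .
\]
For any function $a(F)$ and any field $Y$,
\begin{align*}
F^{n-1}\diver(F^{1-n}aY)&=a\diver Y+(\dot a+(2-2n)a)\,p\cdot Y,\\
F^{n-1}\diver(F^{1-n}waY)&=wa\diver Y+w(\dot a-2na)\,p\cdot Y+2a\,Bp\cdot Y .
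\end{align*}
So the coefficients of the linear terms in $F^{n-1}\diver(F^{1-n}V)$ are
\begin{align*}
\ell_1&:\quad\dot a_2-(2n+1)a_2+2w\bigl(a_1+\dot a_3-(2n+1)a_3\bigr)=-2,\\
\ell_2&:\quad w\bigl(a_1+\dot a_3-(2n+1)a_3\bigr)=0,\\
\ell_3&:\quad\dot a_1-2a_1-\dot a_2+(2n+1)a_2=0,\\
\ell_4&:\quad w(2a_3-\dot a_3-a_2)=0,\\
\ell_5&:\quad2a_3-\dot a_3-a_2=0 .
\end{align*}
Collecting the quadratic terms, and using $\nabla s^{-1}=s^{-3}FBp$ and \eqref{divLs}, we get \eqref{identity}.
\end{proof}

We now show that $Q$ is positive. At a given point choose an orthonormal basis $e_1,\dots,e_{2n}$ with $p=|p|e_1$ and $e_{2j}=Je_{2j-1}$. Let $|\xi|_A^2=A\xi\cdot\xi$, and let $|\cdot|_*$ be the dual norm. Set
\[
b_j=|Be_j|_A,\qquad b^2=\sum_{j\ge3}b_j^2,\qquad
E=b^2+\frac{a_1}{s^2}\,b_1^2+(F+a_1w)\,b_2^2 .
\]

\begin{lemma}\label{lem_pos}
There is an absolute constant $\varepsilon>0$ such that, at every point where $\delta:=\min\{1-F,1/n\}\le\varepsilon$,
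\[
Q-\frac{F}{2\varpi s^2}\,|V|_*^2\ge\frac\varpi2\,E .
\]
\end{lemma}

We choose $n_0\ge\max\{1/\varepsilon,51\}$ and $r_0=\varepsilon/2$. Since $|\nabla\varphi|<1$, we have $1-F\le2d(\cdot,\partial\Omega)$. So the lemma applies everywhere in an admissible set.

\begin{proof}
By homogeneity we may take $\varpi=1$ and $z=\zeta$. All constants in this proof are absolute. Let $\xi^\perp$ be the component of $\xi$ orthogonal to $e_1,e_2$, and write $G_{ij}=e_i\cdot Ge_j$.

Lemma \ref{lem_z} gives $|z|\le1$, $|z^\perp|\le\sqrt w$ and
\begin{equation}\label{b1}
|\xi|\le|\xi|_A,\qquad|e_1\cdot\xi|\le\sqrt w\,|\xi|_A,\qquad|z\cdot\xi|\le\sqrt{w/k}\,|\xi|_A .
\end{equation}
It also shows that $T\xi-\xi$ is a combination of $p$, $z$ and $J(z+p)$ with coefficients $O(w^{-1/2}|\xi|_A)$. Using the symmetry of $B$, we deduce
\begin{equation}\label{b2}
\begin{gathered}
|Ge_j|\le Cw^{-1/2}b_j,\qquad|(Ge_j)^\perp|\le Cb_j,\\
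|B_{1j}|\le\sqrt w\,b_j,\qquad|(Be_1)^\perp|\le\sqrt w\,b,\qquad|(Be_2)^\perp|\le b .
\end{gathered}
\end{equation}
Note also that $t\le s^2\le1$, $a_1\le s^2$ and $w\le F+a_1w$.

\emph{The main terms.} Since $s^2=a_1+Ft$,
\[
\tr(BG)-\frac F{s^2}Bp\cdot Gp-a_1\,GJp\cdot BJp=E .
\]
By \eqref{b1} we have $|Bz\cdot B'p|\le\sqrt{w/k}\,(b^2+2b_1b_2)$ and $|Y_4|_*\le2b_2/\sqrt k$. Moreover $|Bp|_A\le sb_1$. Hence
\begin{equation}\label{mainterms}
3a_1|Bz\cdot B'p|\le\frac{3E}{\sqrt k},\qquad
\frac{Fa_1}{s^2}|Bp\cdot Y_4|\le\frac{E}{\sqrt k},\qquad
\frac{Fa_1^2}{s^2}|Y_4|_*^2\le\frac{4E}k .
\end{equation}

\emph{The remaining terms.} Bernoulli's inequality gives $a_2\le a_1$. Therefore
\[
0\le a_2\le\delta,\qquad0\le a_3\le a_1/n\le\delta,\qquad\delta^2\le\delta a_1,\qquad na_3^2\le\delta a_1 .
\]
With $S=b^2+b_1b+\sqrt w\,b_2(b_1+b)+wb_2^2$, it follows that
\begin{equation}\label{small}
s^{-1}\bigl(\delta S+a_3\sqrt n\,b_1b\bigr)\le C\sqrt\delta\,E .
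\end{equation}
Put $D=G_{22}B_{11}-G_{21}B_{12}$. Recall that $B'_{ij}=BJe_i\cdot Je_j$. From \eqref{b1} and \eqref{b2} we read off
\begin{gather*}
w\,(GB')_{11}=O(S),\qquad(GB')_{22}=D+O(S),\qquad\tr(BB')=O(S),\\
\sum_{i\ge3}(GB')_{ii}=\sum_j(Ge_j)^\perp\cdot(B'e_j)^\perp=O(S),\\
Bp\cdot Y_1=\sqrt t\sum_{j\ge2}\bigl(B_{1j}(Bz)_j-(Bz)_1B_{jj}\bigr)=\sqrt t\;O(S+\sqrt n\,b_1b),\\
Bp\cdot Y_2=\sqrt t\;O(S),\qquad Bp\cdot Y_3=\sqrt t\;O(S),\qquad Bp\cdot Y_5=0 .
\end{gather*}
The last two terms of $Q_3$ add up to
\[
t\Bigl(D+B_{12}\sum_{j\ge3}(JG)_{jj}+J(Be_1)^\perp\cdot(Ge_2)^\perp\Bigr)=tD+O(S+\sqrt n\,b_1b).
\]
Consequently
\[
Q_2=D+O(S),\qquad Q_3=w\tr(BG)+(t+2w)D+O(S+\sqrt n\,b_1b),
\]
where $\tr(BG)=\sum b_j^2\ge0$.

Next we show that $\delta|D|\le C\sqrt\delta\,E$. If $F\ge1/2$, this follows from $|D|\le Cb_1b_2$ and $\delta^2\le\delta a_1$. If $F\le1/2$, then $b_1^2\le2E$, and we use the equation $\tr G=0$. Together with $Ge_1\cdot Be_1=b_1^2$, it gives
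\[
D=-b_1^2+(Ge_1)^\perp\cdot(Be_1)^\perp-B_{11}\sum_{j\ge3}G_{jj}=O(b_1^2+\sqrt n\,b_1b).
\]
This suffices, since $\delta\sqrt n\le\sqrt\delta$.

Finally $|V-a_1Y_4|_*\le C\delta(b+b_1+b_2)+Ca_3\sqrt n\,b$, so that
\[
Fs^{-2}|V-a_1Y_4|_*^2\le C\delta E .
\]
Combining these estimates with \eqref{mainterms} and \eqref{small}, we obtain
\[
Q-\frac F{2s^2}|V|_*^2\ge\Bigl(1-\frac4{\sqrt k}-\frac4k-C\sqrt\delta\Bigr)E=(0.56-C\sqrt\delta)\,E .\qedhere
\]
\end{proof}

On $\Sigma=\partial\Omega$ we have $F=1$ and $p=s\nu$. Hence \eqref{Dz} and $\diver v=0$ give
\begin{equation}\label{bdry}
\Lambda s\cdot\nu=2ns\beta-G\nu\cdot\nu=-\nabla_\nu v\cdot\nu=H\beta+\diver_\Sigma v^{\top},
\end{equation}
where $v^\top$ is the tangential part of $v$.

We also record the equality case. If $B\equiv0$ on a component of $\Omega$, then $p$ solves the ordinary differential equation $\nabla_{\dot\gamma}p=N(p)\dot\gamma$ along every curve $\gamma$ in it. So $\varphi-\varphi_y$ is constant there for some $y$, and the component is a geodesic ball.

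\subsection*{The monotonicity formula}
For a regular value $\mu$ of a function $u$, let $\Omega_\mu=\{u>\mu\}$ and $\Sigma_\mu=\{u=\mu\}$. We solve \eqref{aux} on $\Omega_\mu$ and define
\[
\Phi(\mu)=\int_{\Sigma_\mu}|\nabla u|^2\beta .
\]
Suppose that $u$ is smooth, and let $\psi=\partial_\mu\varphi$. Differentiating \eqref{aux} gives
\[
\diver\Lambda\psi=0\quad\text{in }\Omega_\mu,\qquad\psi=s/|\nabla u|\quad\text{on }\Sigma_\mu .
\]
This elliptic equation has no zeroth order term. So $\psi$ lies between its extreme boundary values, and in particular $\psi>0$. The function $\omega=s/\psi$ equals $|\nabla u|$ on $\Sigma_\mu$.

\begin{lemma}\label{lem_mono}
If $u$ is smooth, $\mu$ is a regular value and $\Omega_\mu$ is admissible, then
\[
\Phi'(\mu)\ge2\int_{\Sigma_\mu}\beta\,\Delta u+\int_{\Omega_\mu}\varpi F^{-n}\Bigl(\frac{FE}{\psi}+\psi\,|\nabla\omega|_A^2\Bigr).
\]
\end{lemma}

\begin{proof}
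Since $\Phi(\mu)=\int_{\Omega_\mu}v\cdot\nabla|\nabla u|^2$ and $\partial_\mu v=-\Lambda\psi$, we have
\[
\Phi'(\mu)=-2\int_{\Sigma_\mu}v\cdot\nabla|\nabla u|-\int_{\Sigma_\mu}\omega^2\Lambda\psi\cdot\nu .
\]
Integrate the tangential part of the first term by parts. Using $\Delta u=-\partial_\nu|\nabla u|-H|\nabla u|$ and \eqref{bdry}, we find
\[
\Phi'(\mu)=2\int_{\Sigma_\mu}\beta\,\Delta u+\int_{\Sigma_\mu}\bigl(2\omega(\Lambda s+s^{-1}F^{1-n}V)-\omega^2\Lambda\psi\bigr)\cdot\nu ,
\]
because $V=0$ on $\Sigma_\mu$. As in Picone's identity, $\Lambda s-\omega\Lambda\psi=\psi F^{-n}T\nabla\omega$. By Lemma \ref{lem_id}, the divergence of the field in the last integral is therefore
\[
2F^{-n}\Bigl(\frac{FQ}\psi+\frac Fs\,V\cdot\nabla\omega+\varpi\psi|\nabla\omega|_A^2\Bigr).
\]
Young's inequality gives
\[
\frac Fs\,|V\cdot\nabla\omega|\le\frac{F^2|V|_*^2}{2\varpi\psi s^2}+\frac{\varpi\psi}2|\nabla\omega|_A^2 ,
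\]
and Lemma \ref{lem_pos} completes the proof.
\end{proof}

To integrate this inequality we have to cross critical levels. We measure the lack of symmetry at a regular level by
\[
\mathcal D(\mu)=\int_{\Omega_\mu}(1-F)|B|^2+\inf_\chi\int_{\Sigma_\mu}(|\nabla u|-\chi)^2 ,
\]
where $\chi$ runs over the locally constant functions on $\overline{\Omega_\mu}$.

\begin{lemma}\label{lem_int}
Let $U\subset B(o,L)$ be admissible and of class $C^{2,\alpha}$. Let $u\in C^{2,\alpha}(\overline U)$ satisfy $u>\mu_0$ in $U$, and $u=\mu_0$, $\nabla u\ne0$ on $\partial U$. Let $f$ be continuous, and let $\mathcal I\subset(\mu_0,\max u)$ be a compact interval of regular values. Then
\begin{equation}\label{integrated}
\Phi(\mu_0)+\gamma\int_{\mathcal I}\mathcal D(\mu)\,d\mu\le4e^{(k+1)L}\sup_U|\Delta u+f(u)|\int_U|\nabla u| .
\end{equation}
The constant $\gamma>0$ depends only on $o$, on $\mathcal I$ and on $u$ near $\{u\ge\min\mathcal I\}$. It is uniform under perturbations of $u$ which are small in $C^2$ and bounded in $C^{2,\alpha}$.
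\end{lemma}

\begin{proof}
All terms in \eqref{integrated} are continuous under such perturbations. After extending $u$ slightly beyond $\overline U$, we may thus assume that $u$ is a smooth Morse function, provided that $\gamma$ is uniform. We may also assume that its critical points $x_1,\dots,x_m$ in $U$ have distinct values $\mu_1<\dots<\mu_m$.

The function $f(u)$ is constant on $\Sigma_\mu$. So \eqref{beta} gives
\begin{equation}\label{err}
2\Bigl|\int_{\Sigma_\mu}\beta\,\Delta u\Bigr|\le4e^{(k+1)L}\sup|\Delta u+f(u)|\;|\Sigma_\mu| .
\end{equation}
The volume integral in Lemma \ref{lem_mono} is always nonnegative. For $\mu\in\mathcal I$ the functions $w$, $F$, $\psi$ are uniformly bounded above and away from zero, and $E\ge w(1-F)|B|^2$. By the Poincar\'e and trace inequalities applied to $\omega$, that integral is then at least $\gamma\mathcal D(\mu)$.

For small $\rho>0$ let $\vartheta_i\ge0$ be a cutoff function supported in $B(x_i,\rho)$ and equal to $1$ near $x_i$. Put $\vartheta_0=\vartheta_{m+1}=0$. For $\eta>0$ small in terms of $\rho$, the function
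\[
u_i=u-\eta\vartheta_i+\eta\vartheta_{i+1},\qquad0\le i<m,
\]
has no critical values in $[\mu_i,\mu_{i+1}]$. Let $\Phi_i$ be the associated function, and put $\Phi_m(\mu_m)=0$. This is consistent with the fact that $u_m=u-\eta\vartheta_m<\mu_m$.

We have $\{u_i>\mu_i\}\subset\{u_{i-1}>\mu_i\}$, and these sets agree outside $B(x_i,\rho)$. By Lemma \ref{lem_ex}, on the common boundary $\beta$ is at least as large for the smaller set. Inside $B(x_i,\rho)$ the gradients of $u_i$ and $u_{i-1}$ are $O(\rho)$. The two level sets have bounded area, so $\int|\beta|$ is bounded by \eqref{beta}. Hence
\[
\Phi_i(\mu_i)\ge\Phi_{i-1}(\mu_i)-C\rho^2,\qquad1\le i\le m .
\]
Now integrate Lemma \ref{lem_mono} for $u_i$ over $[\mu_i,\mu_{i+1}]$, and sum over $i$. Use \eqref{err} and the coarea formula. Letting $\eta\to0$ and then $\rho\to0$ gives \eqref{integrated}.
\end{proof}

Solutions of \eqref{eq} are locally of class $C^{2,\alpha}$, so Lemma \ref{lem_int} applies to them. The last lemma turns $\mathcal D=0$ into symmetry.

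\begin{lemma}\label{lem_rigid}
Let $u$ be a positive solution of \eqref{eq} in a connected open set $\Omega$, which tends to zero at $\partial\Omega$ and at infinity. Suppose that $\int_{\mathcal I}\mathcal D=0$ for a nontrivial compact interval $\mathcal I\subset(0,\max u)$ of regular values. Then $u$ is radial about a point $y$, and $\Omega$ is either $M$ or a ball centered at $y$.
\end{lemma}

\begin{proof}
By continuity $\mathcal D\equiv0$ on $\mathcal I$. So, for $\mu\in\mathcal I$, each component of $\Omega_\mu$ is a geodesic ball, on whose boundary $|\nabla u|$ is constant. On a component of $u^{-1}(\mathcal I)$ the function $|\nabla u|$ is thus a function of $u$, and the level spheres are parallel. Hence $u$ is radial in an annulus whose outer sphere bounds a ball contained in $\Omega$. Let $y$ be its center.

Let $B(y,R)$, with $R\le\infty$, be the largest ball about $y$ contained in $\Omega$. For an isometry $\iota$ fixing $y$, the function $u\circ\iota-u$ solves a linear equation with bounded potential in $B(y,R)$, and it vanishes on the annulus. By unique continuation \cite{Ar} it vanishes identically. So $u$ is radial in $B(y,R)$.

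If $R<\infty$, then $\partial B(y,R)$ meets $\partial\Omega$. Thus $u$ tends to zero on the whole sphere $\partial B(y,R)$. Since $u>0$ and $\Omega$ is connected, $\Omega=B(y,R)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_GNN}]
Let $\Omega=B(o,R)$ and $r=d(\cdot,o)$. By elliptic regularity $u\in C^{2,\alpha}(\overline\Omega)$. As in \cite{GNN}, we have $\partial_ru<0$ at all interior points near $\partial\Omega$. If $f(0)\ge0$, this is Hopf's lemma. If $f(0)<0$, it holds because $\partial_ru\le0$ on $\partial\Omega$, and $\partial_r^2u=-f(0)>0$ at the boundary points where $\partial_ru=0$. So all small positive values are regular, and we fix an interval $\mathcal I$ of them.

Apply Lemma \ref{lem_int} to $u+\eta(R^2-r^2)$, with $\eta>0$ and $\mu_0=0$. The solution of \eqref{aux} on $\Omega$ is $\varphi_o-\log\cosh R$. For this solution $p=q$ and $z=0$, so $\Phi(0)=0$. Letting $\eta\to0$ in \eqref{integrated} gives $\int_{\mathcal I}\mathcal D=0$, and Lemma \ref{lem_rigid} applies.
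\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_Serrin}]
All small $\mu>0$ are regular values. The areas $|\Sigma_\mu|$ stay bounded as $\mu\to0$, since $\int_{\Sigma_\mu}|\nabla u|=\int_{\Omega_\mu}f(u)$. By \eqref{beta},
\[
\Phi(\mu)=\int_{\Sigma_\mu}(|\nabla u|^2-c^2)\beta\longrightarrow0\qquad\text{as }\mu\to0 .
\]
Fix an interval $\mathcal I$ of regular values and let $\mu_0\to0$ in \eqref{integrated}. We get $\int_{\mathcal I}\mathcal D=0$, and Lemma \ref{lem_rigid} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_entire}]
Now $u$ is smooth, so its regular values form an open set of full measure in $(0,\max u)$. Since $|f(u)|\le Cu$, Harnack's inequality and interior estimates give $|\nabla u|\le Cu$. For small $\mu$ we have $\Omega_\mu\subset B(o,L)$ with $e^L\le C\mu^{-1/(n+51)}$. By the coarea formula,
\[
\int_\mu^{2\mu}|\Sigma_\sigma|\,d\sigma\le C\mu\,|B(o,L)|\le C\mu\,e^{2nL}.
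\]
So there is a regular value $\mu_0\in(\mu,2\mu)$ with $|\Sigma_{\mu_0}|\le Ce^{2nL}$. By \eqref{beta},
\[
|\Phi(\mu_0)|\le C\mu^2e^{(2n+101)L}\le C\mu^{1/(n+51)} .
\]
Letting $\mu\to0$, we conclude as in the previous proof.
\end{proof}

Finally, let $\Sigma=\partial\Omega$ be closed, connected and embedded, with constant mean curvature $H>2n\coth r_0$. A sphere of radius $r$ has mean curvature at most $2n\coth r$. Comparison with a largest inscribed ball therefore shows that $\Omega$ is admissible. By \eqref{bdry}, \eqref{identity} and Lemma \ref{lem_pos},
\[
0=\int_\Sigma H\beta=\int_\Omega s^{-1}F^{1-n}Q\ge\frac12\int_\Omega s^{-1}F^{1-n}\varpi E .
\]
Hence $B\equiv0$ and $\Sigma$ is a geodesic sphere, as stated in the Introduction.

\end{document}
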